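\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{mydef}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\def\Ric{\mathrm{Ric}}
\def\dv{\operatorname{div}}
\def\tr{\operatorname{tr}}
\def\ps{\partial_s}
\def\cR{\mathcal{R}}
\def\Eo{\mathfrak{E}_0}
\def\Nb{\bar N}
\def\gh{\hat g}

\title{Nonlinear Stability of the Friedmann Singularity for the Einstein-Israel-Stewart System with Shear Viscosity Under General Perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider Einstein's equations in $3+1$ dimensions coupled to a causal viscous fluid with pressure law $p=K\rho$, $0\le K<1$, zero bulk viscosity, and shear viscosity proportional to $\rho^{1/2}$. The Friedmann solutions of the Einstein-Euler system carry no shear, so they also solve the viscous system. For an explicit window of transport coefficients, which is sharp up to its endpoints, we prove that their singularity is nonlinearly stable under Sobolev perturbations without symmetry. On every closed oriented three-manifold we obtain an open set of data whose developments end in an isotropic curvature singularity. No scalar field or stiff matter is present, and radiation is included. This gives a rigorous nonlinear form of the stabilization by shear stress predicted by Belinski.
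\end{abstract}

\section{Introduction}
In general relativity, a self-gravitating fluid with shear viscosity is modelled by the Einstein-Israel-Stewart equations \cite{IS}
\begin{equation}\label{EIS}
\begin{cases}
\Ric-\frac12Rg=T,\qquad \dv T=0,\\[2pt]
\tau\Big(\dot\pi^{\perp}+\big(d_1\theta-d_2\dot\rho/\rho\big)\pi\Big)+\pi=-2\eta\sigma,
\end{cases}
\end{equation}
with energy-momentum tensor
\begin{equation}
T=\rho\,u\otimes u+p\,(g+u\otimes u)+\pi .
\end{equation}
Here $g$ has signature $(-,+,+,+)$, $\rho>0$ is the energy density, and $u$ is the unit timelike velocity. The viscous stress $\pi$ is symmetric, trace-free and orthogonal to $u$, so there is no bulk viscosity. A dot denotes $\nabla_u$, and $\perp$ denotes projection orthogonal to $u$. The expansion is $\theta=\dv u$, and the shear $\sigma$ is the symmetric trace-free part of $(\nabla u)^\perp$. The pressure, relaxation time and shear viscosity are given by
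\begin{equation}\label{laws}
p=K\rho,\qquad \frac1\tau=\kappa\sqrt{\frac\rho3},\qquad \eta=\nu\rho\tau,
\end{equation}
with constants $0\le K<1$ and $\kappa,\nu>0$. At $\pi=0$, transverse and longitudinal waves travel at speeds
\begin{equation}\label{speeds}
c_T^2=\frac{\nu}{1+K},\qquad c_L^2=K+\frac43c_T^2 .
\end{equation}
We assume the causality condition $c_L<1$, that is,
\begin{equation}\label{causal}
\nu<\tfrac34(1-K^2).
\end{equation}

The real constants $d_1,d_2$ are arbitrary, and we put $\delta=d_1+(1+K)d_2$. The \emph{truncated} theory has $d_1=d_2=0$. The \emph{full} theory has $d_1=\frac12$ and $d_2=\frac{1+2K}{2(1+K)}$, so that $\delta=1+K$. The full theory obeys the second law of thermodynamics: with temperature $\Theta=\rho^{K/(1+K)}$,
\[
\dv\Big[\Big(\frac{\rho+p}{\Theta}-\frac{\tau|\pi|^2}{4\eta\Theta}\Big)u\Big]=\frac{|\pi|^2}{2\eta\Theta}.
\]

The basic special solutions of the inviscid problem are the homogeneous and isotropic Friedmann solutions. They begin with a big bang or end with a big crunch. For a perfect fluid with $K<1$ this singularity is unstable, because the shear grows faster than the Hubble rate \cite{LK}. Isotropic singularities exist, but they depend on fewer free functions than the general solution \cite{LK,AT}. The generic singularity is expected to oscillate \cite{BKL}, as has been proved for Bianchi IX spacetimes \cite{Ri}. Penrose therefore treated isotropy as a special initial condition, the Weyl curvature hypothesis \cite{Pe,GWa}.

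Stable singularity formation without symmetry was first proved by Rodnianski and Speck \cite{RS1}, for a scalar field or a stiff fluid ($K=1$) near the Friedmann solution. It was extended to the subcritical Kasner range in \cite{FRS}, and to data far from any background in \cite{OPR}. Fluids with $K<1$ \cite{BO2} and collisionless matter \cite{FU} have been added to a scalar field, which then dominates near the singularity. In $3+1$ dimensions and without symmetry, every such theorem that we know of requires a scalar field or a stiff fluid.

It is an old question whether viscosity can make an isotropic singularity stable. Viscous isotropization was proposed by Misner \cite{Mi}, and was studied for homogeneous models in \cite{BK,BNK,GQ}. Belinski \cite{Be} found, by a linearized analysis, a window of parameters in which the shear stress of viscoelastic matter stabilizes the Friedmann singularity. The physical mechanism used below is due to these authors. We know of no proof for the nonlinear inhomogeneous equations, and Theorem \ref{main} supplies one.

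Our starting point is the work of Cao \cite{Cao} on Newtonian stars; see also \cite{Liu}. There the homologous Goldreich-Weber solutions \cite{GW} of the Euler-Poisson system remain exact solutions when a trace-free viscous stress is added. After division by the scale factor, the viscosity damps the non-homologous part of a perturbation. The homologous part is invisible to the stress and is recovered from the energy identity. The Friedmann solutions are the relativistic homologous motions, and the same splitting applies to them. The constraint equations take the place of the energy identity.

The proof also needs a Cauchy theory for \eqref{EIS}. Stability and causality near equilibrium were studied in \cite{HL}. Nonlinear causality conditions with shear, and existence in Gevrey classes, are found in \cite{BDHNR}. To work in Sobolev spaces we construct a microlocal symmetrizer for small $\pi/\rho$ in Appendix \ref{AppB}.

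\section{Rescaled formulation and main results}
\subsection{Friedmann solutions}
Fix $\ell>0$ and set
\begin{equation}
b=\frac{1+3K}{2},\qquad c=\frac{3(1-K)}2=2-b,\qquad \Nb(s)=\ell e^{-(1+b)s},\qquad \epsilon(s)=e^s\Nb(s)=\ell e^{-bs}.
\end{equation}
The flat Friedmann solution on $\mathbb R\times\mathbb T^3$ is
\begin{equation}\label{FLRW}
\bar g=-\Nb^2ds^2+e^{-2s}|dx|^2,\qquad \bar\rho=3\Nb^{-2},\qquad \bar u=\Nb^{-1}\ps,\qquad\bar\pi=0 .
\end{equation}
It solves the Einstein-Euler system and has $\sigma=0$, so it solves \eqref{EIS}. Its singularity is at $s=\infty$, and $\epsilon$ is its comoving Hubble radius.

We put $\iota=1$ if $s$ increases to the future (a big crunch), and $\iota=-1$ if $s$ increases to the past (a big bang). From now on $u$ points towards increasing $s$, and the physical velocity is $\iota u$. Reversing $u$ in \eqref{EIS} is equivalent to changing the sign of $\kappa$. In terms of $P=\pi/\rho$, the energy equation and the relaxation equation therefore read
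\begin{equation}\label{fluid}
\begin{aligned}
&\dot\rho/\rho+(1+K)\theta+P:\sigma=0,\\
&\dot P^\perp+\big(d_1\theta+(1-d_2)\dot\rho/\rho\big)P+2\nu\sigma+\iota\kappa\sqrt{\rho/3}\,P=0 .
\end{aligned}
\end{equation}
We define
\begin{equation}\label{Lmatrix}
\kappa_*=\iota\kappa+3(1+K-\delta),\qquad \mathbb L=\begin{pmatrix}c&3\\-2\nu&-\kappa_*\end{pmatrix}.
\end{equation}
Computing the trace and determinant shows that both eigenvalues of $\mathbb L$ have negative real part if and only if
\begin{equation}\label{window}
c<\kappa_*<\frac{6\nu}{c}.
\end{equation}
In that case let $-\mu_1$ be the larger of the two real parts, and put $\mu_0=\min\{b,c,\mu_1\}$. Note that $0<\mu_0\le1$.

\subsection{Rescaled formulation}
Let $M$ be a closed oriented three-manifold. It admits a global frame $X_1,X_2,X_3$, which can be chosen orthonormal for any given Riemannian metric. Let $\vartheta^i$ be the dual coframe, and write $[X_i,X_j]=\mathsf C_{ij}^lX_l$. Spatial tensors are identified with their components, and Sobolev norms are defined using the $X_i$. On $\mathbb T^3$ we take $X_i=\partial_i$, so $\mathsf C=0$.

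We look for a metric on $[0,\infty)\times M$ of the form
\begin{equation}\label{metric}
g=-N^2ds^2+\gamma_{ij}(\vartheta^i+\epsilon\beta^ids)(\vartheta^j+\epsilon\beta^jds),\qquad N=\Nb\alpha,\qquad\gamma=e^{-2s}q,
\end{equation}
in the generalized wave gauge
\begin{equation}\label{gauge}
\dv_g(ds)=-c\,g^{-1}(ds,ds),\qquad \dv_g\vartheta^i=-3\,g^{-1}(ds,\vartheta^i).
\end{equation}
Let $D_0=\ps$ and $D_i=\epsilon X_i$. The rescaled metric is $\gh_{AB}=\Nb^{-2}g(D_A,D_B)$, for $0\le A,B\le3$. Its components are
\[
\gh_{00}=-\alpha^2+q_{ij}\beta^i\beta^j,\qquad \gh_{0i}=q_{ij}\beta^j,\qquad \gh_{ij}=q_{ij}.
\]

The unit normal $n$ and an orthonormal frame $e_I$ of the slices are defined by
\begin{equation}\label{frame}
Nn=\ps-\beta^iD_i,\qquad Ne_I=\alpha\,(q^{-1/2})_I^iD_i .
\end{equation}
For $v\in\mathbb R^3$ and $\Gamma=\sqrt{1+|v|^2}$, we boost this frame to
\[
u=\Gamma n+v_Ie_I,\qquad f_I=v_In+e_I+\frac{v_Iv_J}{1+\Gamma}e_J .
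\]
The fluid is described by $\phi=\log(\Nb^2\rho/3)$, by the tilt $v$, and by the symmetric trace-free matrix $P_{IJ}=P(f_I,f_J)$. The algebraic conditions on $u$ and $\pi$ then hold identically. We write the second fundamental form as
\begin{equation}
\chi(e_I,e_J)=g(\nabla_{e_I}n,e_J)=N^{-1}(-hI+\Sigma)_{IJ},\qquad\tr\Sigma=0 .
\end{equation}

Finally, we collect the unknowns in the vector
\begin{equation}
W=\big(\gh-\mathrm{diag}(-1,1,1,1),\ m_A,\ \phi,\ v,\ P,\ \zeta,\ \zeta'\big),
\end{equation}
where $m_A=D_A\gh$, $\zeta=\epsilon\mathsf C$ and $\zeta'_i=\epsilon^2X_i\mathsf C$. The solution \eqref{FLRW} is $W=0$. The quantities $h-1$ and $\Sigma$ are smooth functions of $W$ that vanish at $W=0$.

\subsection{Main results}
\begin{mydef}
An initial data set is a smooth collection $(\gamma_0,\chi_0,\rho_0,v_0,P_0)$ on $M$ that satisfies the constraints
\begin{equation}\label{constraints}
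R_\gamma+(\tr\chi)^2-|\chi|^2=2T(n,n),\qquad \dv_\gamma\chi-d\tr\chi=T(n,\cdot).
\end{equation}
Its size at order $k$, with $\gamma_0$ and $\chi_0$ expressed in the frame $X_i$, is
\begin{equation}
\Eo=\|\gamma_0-I\|_{H^{k+1}}+\|\ell\chi_0+I\|_{H^k}+\big\|\big(\log(\ell^2\rho_0/3),\,v_0,\,P_0\big)\big\|_{H^k}+\ell\|\mathsf C\|_{H^{k+1}} .
\end{equation}
\end{mydef}

\begin{theorem}\label{main}
Assume \eqref{laws}, \eqref{causal} and \eqref{window}. Fix $M$, the frame $X_i$, a number $\ell_1>0$ and a rate $\mu\in(0,\mu_0)$. There are an integer $k\ge6$ and constants $\varepsilon_0,C>0$ with the following property.

If $0<\ell\le\ell_1$ and an initial data set satisfies $\Eo\le\varepsilon_0$, then it has a smooth development of the form \eqref{metric} on $[0,\infty)\times M$ that solves \eqref{EIS}. There are $\alpha_\infty,q_\infty\in H^4(M)$, within $C\Eo$ of $1$ and $I$ respectively, such that for all $s\ge0$
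\begin{equation}\label{asymp}
\big\|\big(\alpha-\alpha_\infty,\ q-q_\infty,\ \beta,\ h-1,\ \Sigma,\ N^2\rho-3,\ v,\ P\big)(s)\big\|_{H^4}\le C\Eo e^{-\mu s}.
\end{equation}
Moreover:
\begin{enumerate}
\item Every timelike curve in $[0,\infty)\times M$ has length at most $C\ell$. As $s\to\infty$, the scalar $\Ric_{AB}\Ric^{AB}$ tends to infinity uniformly on $M$.
\item The singularity is isotropic: in the frame $(n,e_I)$, the Weyl tensor satisfies $|\mathrm{Weyl}|\le C\Eo e^{-\mu s}\rho$.
\item The dominant and strong energy conditions hold, and all characteristic speeds of the fluid are less than $1$.
\end{enumerate}
\end{theorem}

On $\mathbb T^3$, where $\mathsf C=0$, this is the nonlinear stability of the singularity of \eqref{FLRW} under perturbations posed on any of its slices. The window cannot be enlarged, except possibly by its endpoints.

\begin{prop}\label{sharp}
Suppose $\kappa_*<c$ or $\kappa_*>6\nu/c$. There is $a>0$ such that, arbitrarily close to the data of \eqref{FLRW}, there are homogeneous data along whose development $(|\Sigma|/h)+|P|$ reaches the value $a$.
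\end{prop}

We outline the proof of Theorem \ref{main}. Because of the laws \eqref{laws}, the rescaled equations depend on time only through the factor $\epsilon(s)$, which multiplies every spatial derivative.

The first step is a low order estimate. The momentum constraint determines the tilt, and the Hamiltonian constraint determines the density. Up to terms carrying a factor $\epsilon$, what remains is a system of ordinary differential equations. In this system the pair $(\Sigma,P)$ is governed by $\mathbb L$, and the homologous mode $h-1$ decays at rate $c$.

The low order estimate loses one derivative. The second step is therefore a crude bound $\|W\|_{H^k}\lesssim\Eo e^{C_*s}$, with $C_*$ independent of $k$. For large $k$, interpolation makes the lost derivative grow more slowly than $\epsilon$ decays. This way of combining low and high order estimates comes from \cite{RS2,FRS}. Wave gauges were used near a big bang in \cite{BO1}.

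\begin{rmk}[Admissible data]
Let $\mathring\gamma$ be any Riemannian metric on $M$, and let $X_i$ be orthonormal for it. The data
\[
\gamma_0=\mathring\gamma,\qquad \chi_0=-\ell^{-1}\mathring\gamma,\qquad \rho_0=3\ell^{-2}+\tfrac12R_{\mathring\gamma},\qquad v_0=0,\qquad P_0=0
\]
satisfy \eqref{constraints} and have $\Eo=O(\ell)$. So the theorem applies to them for small $\ell$. This covers closed and hyperbolic Friedmann solutions near their singularity, and also arbitrarily inhomogeneous spatial geometries.

Near these data, $(\gamma_0,\chi_0,P_0)$ can be prescribed freely. The constraints are then algebraic equations for $(\rho_0,v_0)$, and the implicit function theorem solves them. Thus the open set in the theorem carries all the degrees of freedom of the system.
\end{rmk}

\begin{rmk}[Choice of viscosity coefficients]
For every $K\in[0,1)$, the interval in \eqref{window} is nonempty when $\frac38(1-K)^2<\nu$, and this is compatible with \eqref{causal}. For radiation, $K=\frac13$, we have $c=1$ and obtain the following.
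\begin{itemize}
\item In the full theory, the big crunch is stable when $1<\kappa<6\nu<4$.
\item In the truncated theory, the big bang is stable when $0<4-6\nu<\kappa<3$.
\end{itemize}
The values $\nu=\frac12$, $\kappa=2$ satisfy both conditions. In the full theory the big bang is always unstable, by Proposition \ref{sharp}, since then $\kappa_*=-\kappa$.

The scaling $\eta\propto\rho^{1/2}$, $\tau\propto\rho^{-1/2}$ keeps the relaxation time comparable to the Hubble time. It is an assumption about the matter, and we make no claim for other laws. We do not treat the endpoints of \eqref{window}, and we do not compute $k$.
\end{rmk}

\begin{rmk}[Comparison with the inviscid problem]
If $P=0$, the linearized shear equation is $\ps\Sigma=c\Sigma$. This is the instability described in \cite{LK}. It disappears at $K=1$, where $\Sigma$ tends to a limit that is in general nonzero \cite{RS1}. In Theorem \ref{main} the shear tends to zero. The metric then takes the quasi-isotropic form of \cite{LK}, for an open set of data.
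\end{rmk}

\begin{rmk}[Comparison with the Newtonian problem]
In \cite{Cao} the star expands, the perturbations are radial, and the viscous term is parabolic. Here we follow the solution into the singularity, and the stress propagates at finite speed. No smoothing is available, so the elliptic estimates of \cite{Cao} are replaced by the interpolation argument.
\end{rmk}

We will use two facts about hyperbolic systems. A \emph{symmetrizer} for a real matrix symbol $\mathcal A(\xi)$ is a positive definite symmetric matrix $S(\xi)$, smooth and homogeneous of degree $0$ in $\xi\ne0$, such that $S\mathcal A$ is symmetric.

\begin{lem}[{\cite[Chapter 7]{Me1}, \cite[Chapter 5]{Ta}}]\label{hyp}
\begin{enumerate}
\item Suppose that $\ps U+A^i(s,x)X_iU+B(s,x)U=f$ has a uniformly positive symmetrizer $S(s,x,\xi)$. Suppose that $B$ is bounded, and that $A^i$ and each $\partial_\xi^jS$ on $|\xi|=1$ are bounded and Lipschitz in $(s,x)$. Then
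\[
\|U(s)\|_{L^2}\le C_0e^{C_0s}\|U(0)\|_{L^2}+C_0\int_0^se^{C_0(s-s')}\|f(s')\|_{L^2}\,ds',
\]
where $C_0$ depends only on these bounds, on $M$ and on the frame.
\item Consider a quasilinear system with smooth coefficients and a smooth symmetrizer, defined for values of the unknown in an open set $\mathcal U$. Smooth data with values in $\mathcal U$ give a unique smooth local solution. It continues as long as it stays in a compact subset of $\mathcal U$ and is bounded in $H^4$.
\end{enumerate}
\end{lem}
The references work on $\mathbb R^3$ or $\mathbb T^3$. Part 1 passes to $M$ by a partition of unity, and part 2 follows from it by the same iteration. The next lemma is proved in Appendices \ref{AppA} and \ref{AppB}.

\begin{lem}\label{reform}
There are a ball $\mathcal U$ around $0$ and smooth functions $\mathbb A^i,F$ on $\mathcal U$, depending only on the matter constants and $\iota$, with $F(0)=0$ and the following properties.
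\begin{enumerate}
\item The symbol $\mathbb A^i(W)\xi_i$ has a symmetrizer $S(W,\xi)$ that is smooth in $W\in\mathcal U$.
\item An initial data set with small $\Eo$ determines a smooth $W(0)$ with $\|W(0)\|_{H^k}\le C\Eo$. Every smooth $\mathcal U$-valued solution of
\begin{equation}\label{Weq}
\ps W+\epsilon(s)\,\mathbb A^i(W)X_iW=F(W)
\end{equation}
with this initial value gives a development of the data that solves \eqref{EIS} and \eqref{gauge}. For this solution, $m_A=D_A\gh$, $\zeta=\epsilon\mathsf C$ and $\zeta_i'=\epsilon^2X_i\mathsf C$.
\end{enumerate}
\end{lem}

\subsection{A priori assumptions}
In Sections \ref{low} and \ref{high}, $W$ is a solution as in Lemma \ref{reform} on an interval $[0,s_1]$, and we assume
\begin{equation}\label{apriori}
a_1:=\sup_{0\le s\le s_1}\|W(s)\|_{H^4}\le a_0 .
\end{equation}
The constant $a_0\le1$ is small enough for $W$ to stay in a fixed compact subset of $\mathcal U$. No constant depends on $s_1$ or on $\ell\in(0,\ell_1]$. The constants $C$ and $a_0$ may depend on $k$, but $C_0$ and $C_*$ do not.

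\section{Low order estimates}\label{low}
We write $\cR$ for any finite sum of terms of the forms
\[
\Phi(W)\,\epsilon X_iW,\qquad \Phi(W)\,\zeta,\qquad \Phi(W)\,\zeta',
\]
with $\Phi$ smooth near $0$. This class is closed under multiplication by smooth functions of $W$, and it contains $m_i=\epsilon X_i\gh$ for $i=1,2,3$. Since $H^4$ is an algebra, \eqref{apriori} gives
\begin{equation}\label{Rbound}
\|\cR(s)\|_{H^4}\le C\mathcal D(s),\qquad \mathcal D(s):=e^{-bs}\big(\|W(s)\|_{H^5}+\Eo\big).
\end{equation}

The first lemma identifies the leading part of the equations.

\begin{lem}\label{ODE}
Let $\Omega_{IJ}=Ng(e_I,\nabla_ne_J)$ and $\varrho=h^2-\frac16|\Sigma|^2$. Then
\begin{equation}\label{slaved}
v=\cR,\qquad N^2\rho=3\varrho+\cR,
\end{equation}
and
\begin{align}
\ps\log\alpha&=3(1-h)+\cR,\label{al}\\
\ps q&=2q^{1/2}\big((1-h)I+\Sigma\big)q^{1/2}+\cR,\label{qq}\\
\ps\beta&=-\beta+\cR,\label{be}\\
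\ps h&=ch(1-h)+\tfrac c6|\Sigma|^2+\cR,\label{hh}\\
\ps\Sigma+[\Omega,\Sigma]&=c\Sigma+3\varrho P+\cR,\label{Si}\\
\ps P+[\Omega,P]&=-2\nu\Sigma-\Big(\iota\kappa\sqrt\varrho+3(1+K-\delta)h-(1-d_2)P:\Sigma\Big)P+\cR.\label{PP}
\end{align}
Up to a term $\cR$, the matrix $\Omega$ is linear in $(h-1,\Sigma)$, with coefficients smooth in $q$.
\end{lem}

\begin{proof}
By \eqref{frame}, every smooth function $\Phi$ satisfies
\[
Ne_I\Phi(W)=\cR,\qquad Nn\,\Phi(W)=\ps\Phi(W)+\cR .
\]
The quantities $Ne_I\log N$, and $N$ times the connection coefficients of $\gamma$ in the frame $e_I$, are linear in $(m_i,\zeta)$ with coefficients smooth in $\gh$. Hence, in this frame,
\begin{equation}\label{spatial}
N^2\Ric_\gamma=\cR,\qquad N\,\mathrm{Hess}_\gamma N=\cR,\qquad N^2\nabla^\gamma\chi=\cR .
\end{equation}

\emph{The constraints.} We have $T=\rho\,[u\otimes u+(KI+P)_{IJ}f_I\otimes f_J]$. It follows that
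\[
T(n,e_I)=-\rho\,(\mathcal M(v,P)v)_I,
\]
where $\mathcal M$ is a smooth matrix with $\mathcal M(0,0)=(1+K)I$. Since $N^2\rho=3\alpha^2e^\phi$ is close to $3$, the second equation of \eqref{constraints} and \eqref{spatial} give $v=\cR$.

We may therefore set $v=0$ in any smooth function of $W$, at the cost of a term $\cR$. In particular, $N^2T(n,n)=N^2\rho+\cR$. The first equation of \eqref{constraints} becomes $6h^2-|\Sigma|^2=2N^2\rho+\cR$, which proves \eqref{slaved}.

\emph{The metric.} Equation \eqref{qq} is the identity $\ps\gamma=2N\chi+\mathcal L_{\epsilon\beta}\gamma$. Next, the vector fields dual to $ds$ and $\vartheta^i$ are $-n/N$ and $\epsilon\beta^in/N+\gamma^{ij}X_j$. Taking their divergences gives
\[
\begin{aligned}
N^2\dv_g(ds)&=3h+Nn(\log N),\\
N^2\epsilon^{-1}\dv_g\vartheta^i&=-\beta^iN^2\dv_g(ds)+\ps\beta^i-b\beta^i+\cR .
\end{aligned}
\]
By \eqref{gauge}, the left-hand sides equal $c$ and $-3\beta^i$. Thus
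\begin{equation}\label{lapse}
Nn(\log N)=c-3h .
\end{equation}
Since $b+c=2$, we obtain \eqref{al} and \eqref{be}.

The matrix $\Omega$ is antisymmetric, and $\nabla_ne_J=[n,e_J]+\nabla_{e_J}n$. So, up to sign and a term $\cR$, $\Omega$ is the antisymmetric part of $(\ps q^{-1/2})q^{1/2}$. Together with \eqref{qq}, this proves the last assertion of the lemma.

\emph{The second fundamental form.} On vectors tangent to the slices,
\[
\nabla_n\chi+(\tr\chi)\chi=N^{-1}\mathrm{Hess}_\gamma N-\Ric_\gamma+\Ric .
\]
By Einstein's equations and \eqref{slaved}, $N^2\Ric(e_I,e_J)=\varrho\,(cI+3P)_{IJ}+\cR$. Multiply the evolution equation by $N^2$, and use \eqref{spatial} and \eqref{lapse}. For the matrix $\mathsf K=-hI+\Sigma$ we find
\[
\ps\mathsf K+[\Omega,\mathsf K]=(c-3h)\mathsf K+3h\mathsf K+\varrho\,(cI+3P)+\cR .
\]
The trace of this equation is \eqref{hh}, and its trace-free part is \eqref{Si}.

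\emph{The stress.} By \eqref{Weq}, $\ps P$ equals the corresponding component of $F(W)$ plus a term $\cR$. Since $m_i,v,\zeta,\zeta'$ are all of class $\cR$, it is enough to evaluate $F$ where they vanish. That is, we may compute with a homogeneous fluid on a homogeneous, spatially flat metric, at an instant when $v=0$.

In that situation the momentum equation reads $((1+K)I+P)\,n(v)=0$. Hence $\nabla u=\nabla n$ at that instant, and so
\[
N\theta=-3h,\qquad N\sigma=\Sigma,\qquad N\dot P^\perp=\ps P+[\Omega,P].
\]
Eliminating $\dot\rho/\rho$ from \eqref{fluid} g%
ives
\[
\dot P^\perp+\big((\delta-1-K)\theta-(1-d_2)P:\sigma\big)P+2\nu\sigma+\iota\kappa\sqrt{\rho/3}\,P=0 .
\]
Multiplying by $N$ and using \eqref{slaved} proves \eqref{PP}.
\end{proof}

The next lemma controls the low order norm in terms of $\mathcal D$.

\begin{lem}\label{lowest}
Let $Y=(h-1,\Sigma,P,\beta)$ and $\Lambda=\sup_{[0,s_1]}e^{\mu s}\mathcal D(s)$. If $a_0$ is small enough, then on $[0,s_1]$
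\begin{equation}\label{lowbound}
e^{\mu s}\big\|(Y,\ \ps\alpha,\ \ps q,\ v,\ N^2\rho-3)\big\|_{H^4}+\|W\|_{H^4}\le C\Lambda .
\end{equation}
\end{lem}

\begin{proof}
Equations \eqref{be}--\eqref{PP} have the form
\[
\ps Y=\mathcal LY+\mathcal Q+\cR .
\]
The constant matrix $\mathcal L$ acts as $-c$ on $h-1$, as $-1$ on $\beta$, and as $\mathbb L$ on each pair $(\Sigma_{IJ},P_{IJ})$. The term $\mathcal Q$ is quadratic in $Y$, with coefficients smooth in $W$. Therefore $\|\mathcal Q\|_{H^4}\le Ca_0\|Y\|_{H^4}$.

Choose $\mu'\in(\mu,\mu_0)$. Then $|e^{s\mathcal L}|\le Ce^{-\mu's}$ for $s\ge0$. Put $y=\sup_{[0,s_1]}e^{\mu s}\|Y\|_{H^4}$. Duhamel's formula, \eqref{Rbound} and the inequality $\Eo\le\Lambda$ give
\[
y\le C\Eo+\frac{C}{\mu'-\mu}\,(a_0y+\Lambda)\le C\Lambda+Ca_0y .
\]
For small $a_0$, this yields $y\le C\Lambda$. The bounds on $\ps\alpha$, $\ps q$, $v$ and $N^2\rho-3$ now follow from \eqref{slaved}--\eqref{qq}. Integrating in $s$ gives $\|(\alpha-1,q-I)\|_{H^4}\le C\Lambda$.

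It remains to bound the components of $W$. The metric $\gh$ is a smooth function of $(\alpha,\beta,q)$. Its derivative $m_0=\ps\gh$ is controlled by \eqref{al}--\eqref{be}. The components $m_i,v,\zeta,\zeta'$ are of class $\cR$, and $P$ is part of $Y$. Finally, $\phi$ is determined by $3\alpha^2e^\phi=N^2\rho$. Hence $\|W\|_{H^4}\le C\Lambda$.
\end{proof}

\section{Higher-order spatial derivatives}\label{high}
Here we use nothing about \eqref{Weq} except its form and its symmetrizer.

\begin{lem}\label{highest}
There is a constant $C_*$, independent of $k$, with the following property. For every $k\ge6$, if $a_0$ is small enough depending on $k$, then
\begin{equation}\label{highbound}
\|W(s)\|_{H^k}\le C\Eo e^{C_*s}\qquad\text{on }[0,s_1].
\end{equation}
\end{lem}

\begin{proof}
By \eqref{apriori}, Sobolev embedding and \eqref{Weq}, the function $W$ is Lipschitz in $(s,x)$, with a bound independent of $k$. The same is true of $\epsilon$. So Lemma \ref{hyp} applies to the operator
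\[
\mathcal H=\ps+\epsilon\,\mathbb A^i(W)X_i-F'(0)
\]
with the symmetrizer $S(W,\xi)$. The resulting constant $C_0$ is independent of $k$.

Write $F(W)=F'(0)W+F_2(W)$, where $F_2$ vanishes to second order at $0$. Let $X^J$ be a product of at most $k$ of the fields $X_i$. Then
\[
\mathcal H(X^JW)=X^JF_2(W)-\epsilon\,[X^J,\mathbb A^i(W)X_i]W .
\]
The Moser inequalities give
\[
\|F_2(W)\|_{H^k}\le C\|W\|_{L^\infty}\|W\|_{H^k},\qquad
\big\|[X^J,\mathbb A^i(W)X_i]W\big\|_{L^2}\le C(1+\|W\|_{C^1})\|W\|_{H^k}.
\]
Apply Lemma \ref{hyp} to each $X^JW$ and sum. For $E(s)=e^{-C_0s}\|W(s)\|_{H^k}$ we obtain
\[
E(s)\le C\Eo+C\int_0^s\big(a_0+\epsilon(s')\big)E(s')\,ds' .
\]
We have $\int_0^\infty\epsilon\,ds\le\ell_1/b$, and we choose $a_0$ so that $Ca_0\le1$. Gr\"onwall's inequality then gives \eqref{highbound} with $C_*=C_0+1$.
\end{proof}

\section{Proof of Theorem \ref{main}}
\begin{proof}[Proof of Theorem \ref{main}]
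Choose $k\ge6$ so large that $r=1/(k-4)$ satisfies $rC_*\le b-\mu$. Then fix $a_0$ so that Lemmas \ref{lowest} and \ref{highest} hold. For small $\varepsilon_0$, Lemmas \ref{hyp} and \ref{reform} give a local solution that satisfies \eqref{apriori} on some interval $[0,s_1]$.

On any such interval, interpolation and \eqref{highbound} give
\[
\|W\|_{H^5}\le C\|W\|_{H^4}^{1-r}\|W\|_{H^k}^r\le Ca_1^{1-r}\Eo^re^{(b-\mu)s}.
\]
Consequently $\Lambda\le C(a_1^{1-r}\Eo^r+\Eo)$. By \eqref{lowbound} we also have $a_1\le C\Lambda$. Young's inequality now yields
\begin{equation}\label{closed}
a_1+\Lambda\le C\Eo .
\end{equation}
Take $\varepsilon_0$ so small that $C\varepsilon_0\le a_0/2$. Then \eqref{closed} strictly improves \eqref{apriori}. By continuity and part 2 of Lemma \ref{hyp}, the solution exists for all $s\ge0$ and satisfies \eqref{closed} there.

By \eqref{lowbound}, $\ps\alpha$ and $\ps q$ are $O(\Eo e^{-\mu s})$ in $H^4$. So $\alpha$ and $q$ converge, and \eqref{asymp} follows. We turn to the three geometric statements.

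1. A timelike curve has length at most $\int_0^\infty\sup_MN\,ds\le C\ell$. Einstein's equations give
\[
\Ric_{AB}\Ric^{AB}=T_{AB}T^{AB}=\rho^2(1+3K^2+|P|^2),
\]
and $\rho\ge\Nb^{-2}$, which tends to infinity.

2. By the Gauss equation, the electric part of the Weyl tensor is the trace-free part of
\[
\Ric_\gamma+(\tr\chi)\chi-\chi^2-\tfrac12T,
\]
with $T$ restricted to the slice. By the Codazzi equation, the magnetic part is the symmetrized curl of $\chi$. Using \eqref{spatial}, \eqref{slaved} and \eqref{closed}, we get
\[
N^2|\mathrm{Weyl}|\le C(|\Sigma|+|P|+\mathcal D)\le C\Eo e^{-\mu s}.
\]
Since $N^2\rho$ is close to $3$, this is the claim.

3. The principal pressures are $\rho(K+O(\Eo))$, with $0\le K<1$. This gives the energy conditions. By Appendix \ref{AppB}, the characteristic speeds in the rest frame are real. They are close to $0$, $\pm c_T$ and $\pm c_L$, and $c_L<1$ by \eqref{causal}.
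\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Take $M=\mathbb T^3$, $v=\beta=0$, and spatially constant $\alpha,h,q,\Sigma,P$, with the last three diagonal. Solve \eqref{al}, \eqref{qq} and \eqref{hh}--\eqref{PP} with $\cR=0$ and $\Omega=0$, and define $\rho$ by $N^2\rho=3\varrho$. By the computations in Lemma \ref{ODE}, the constraints and the spatial Einstein equations hold. So all of Einstein's equations hold, and hence $\dv T=0$. The relaxation equation then follows from \eqref{PP}.

The equations for $(h,\Sigma,P)$ form an autonomous system with equilibrium $(1,0,0)$. Under the hypothesis, $\mathbb L$ has an eigenvalue with positive real part. Hence there are solutions that start arbitrarily near the equilibrium and leave a fixed small ball around it. Inside that ball, \eqref{hh} gives
\[
|h-1|\le|h(0)-1|+C\sup|\Sigma|^2 .
\]
Therefore $(\Sigma,P)$ must reach a fixed size, while $h$ stays near $1$.
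\end{proof}

\appendix
\section{Reformulation of the system}\label{AppA}
We prove Lemma \ref{reform}, except for the symmetrizer of the fluid equations. We follow the usual reduction with gauge source functions \cite{Fr,RiB}. Define the vector field
\[
Z=\big(\dv_g(ds)+c\,g^{-1}(ds,ds)\big)\ps+\big(\dv_g\vartheta^i+3g^{-1}(ds,\vartheta^i)\big)X_i .
\]
In local coordinates, the components of $Z$ are minus the contracted Christoffel symbols, plus terms with no derivatives of $g$. Hence the reduced equation
\begin{equation}\label{reduced}
\Ric+\tfrac12\mathcal L_Zg=T-\tfrac12(\tr_gT)\,g
\end{equation}
has as its principal part $-\frac12$ times the scalar wave operator, acting on the components of $g$.

The frame $D_A$ satisfies
\[
[D_0,D_i]=-bD_i,\qquad [D_i,D_j]=\zeta^l_{ij}D_l,\qquad D_0\zeta=-b\zeta,\qquad D_i\zeta=\zeta_i',
\]
and each $D_A\log\Nb$ is constant. By Koszul's formula, the connection coefficients of $g$ in this frame are smooth functions of $(\gh,m,\zeta)$, with no explicit dependence on $(s,x)$. The same holds for $g(Z,D_A)$. Also, $T(D_A,D_B)$ is $3e^\phi$ times a smooth function of $(\gh,v,P)$.

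Evaluating \eqref{reduced} on $(D_A,D_B)$ therefore gives a smooth function $Q$ and the first order system
\begin{equation}\label{wave}
\begin{aligned}
&\ps\gh=m_0,\qquad \ps m_i-D_im_0=-bm_i,\qquad\ps\zeta=-b\zeta,\qquad\ps\zeta'=-2b\zeta',\\
&\gh^{00}\ps m_0+2\gh^{0i}D_im_0+\gh^{ij}D_im_j=Q(W).
\end{aligned}
\end{equation}
This system is symmetrized by the weight $-\gh^{00}$ on $m_0$, the matrix $\gh^{ij}$ on the $m_i$, and the identity on the other components. The relation $m_i=D_i\gh$ propagates, because
\[
\ps(m_i-D_i\gh)=-b(m_i-D_i\gh).
\]

The fluid equations are \eqref{fluid} and $(\dv T)(f_I)=0$. These are nine equations for $(\phi,v,P)$. The vectors $\Nb u$ and $\Nb f_I$ are combinations of the $D_A$ with coefficients smooth in $(\gh,v)$. Moreover, $\Nb\sqrt{\rho/3}=e^{\phi/2}$. So, after multiplication by the appropriate powers of $\Nb$ and $\rho$, the fluid equations take the form
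\begin{equation}\label{fluidW}
L^A(W)D_A(\phi,v,P)=Q'(W).
\end{equation}
Derivatives of the metric enter \eqref{fluidW} only through the undifferentiated unknowns $m_A$. By \eqref{symbol} below, $L^0$ is invertible near $W=0$.

Together, \eqref{wave} and \eqref{fluidW} have the form \eqref{Weq}, with a block diagonal principal part. We have $F(0)=0$ because \eqref{FLRW} satisfies \eqref{EIS} and \eqref{gauge}.

At $s=0$ we set
\[
\alpha=1,\qquad\beta=0,\qquad q=\gamma_0,\qquad\ps q=2(\gamma_0+\ell\chi_0).
\]
We choose $\ps\alpha$ and $\ps\beta$ so that $Z=0$ at $s=0$. This is possible by the formulas preceding \eqref{lapse}, and it gives $\|W(0)\|_{H^k}\le C\Eo$.

As usual, \eqref{constraints} and \eqref{reduced} then imply $\nabla Z=0$ at $s=0$. The fluid equations contain $\dv T=0$. So the contracted Bianchi identity applied to \eqref{reduced} gives
\[
\Box_gZ+\Ric(Z)=0 .
\]
Hence $Z$ vanishes identically, and \eqref{EIS} and \eqref{gauge} hold.

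\section{Construction of the symmetrizer}\label{AppB}
It remains to symmetrize \eqref{fluidW} near $W=0$. The difficulty is that the double shear wave speed can split when $P\ne0$, while the acoustic matrix is in general not symmetric. We show that its Schur complement on the transverse plane is symmetric, and we build the symmetrizer by a contour integral. The argument is related to the full symmetrizers of Friedrichs and Lax; see \cite{Me2}.

\emph{The symbol.} Fix $\xi\in\mathbb R^3$ with $|\xi|=1$, and consider the covector $\Xi=\lambda\,ds+\epsilon^{-1}\xi_i\vartheta^i$. Put
\[
\omega=\Nb\,\Xi(u),\qquad z_I=\Nb\,\Xi(f_I),\qquad J=(1+K)I+P,\qquad y=Pz .
\]
The quantities $\omega$ and $z$ are affine in $\lambda$ and smooth in $W$. At $W=0$ they equal $\lambda$ and $\xi$.

We describe a variation of the fluid variables by three quantities: the variation $\varphi$ of $\log\rho$, the variation $\psi_If_I$ of $u$, and the components $\Pi_{IJ}$ of the variation of the tensor $P$ on $(f_I,f_J)$. The matrix $\Pi$ is symmetric and trace-free. These are related to the variations of $(\phi,v,P_{IJ})$ by an invertible linear map that is smooth in $W$ and independent of $\Xi$. So it suffices to work with $(\varphi,\psi,\Pi)\in\mathbb R^9$.

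Since $P(u,\cdot)=0$, the variation of the tensor $P$ takes the value $-(P\psi)_I$ on $(u,f_I)$. The principal symbol is therefore
\begin{equation}\label{symbol}
L(\lambda)\begin{pmatrix}\varphi\\\psi\\\Pi\end{pmatrix}=
\begin{pmatrix}
\omega\varphi+Jz\cdot\psi\\
\omega J\psi+(Kz+y)\varphi+\Pi z\\
\omega\Pi+2\nu(z\otimes\psi)^{\circ}+\big(d_1z\cdot\psi+(1-d_2)\omega\varphi\big)P
\end{pmatrix},
\end{equation}
where $\circ$ denotes the symmetric trace-free part. Write $L(\lambda)=L^0(\lambda+\mathcal A)$. We must symmetrize $\mathcal A=\mathcal A(W,\xi)$.

If $\omega\ne0$, setting the first and third rows equal to zero determines $\varphi$ and $\Pi$ in terms of $\psi$. The second row then equals $\omega^{-1}\mathcal P\psi$, where
\begin{equation}\label{acoustic}
\mathcal P=\omega^2J-\nu(z\cdot z)I-\Big(\frac\nu3+K(1+K)\Big)z\otimes z-K\,z\otimes y-\delta\,y\otimes z-d_2\,y\otimes y .
\end{equation}
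Here $(z\otimes y)\psi=(y\cdot\psi)z$, and dot products are extended bilinearly when $\lambda$ is complex.

If $\omega=0$, the kernel of $L$ contains the three-dimensional space
\[
\{\psi=0,\ (Kz+y)\varphi+\Pi z=0\}.
\]
It follows that at $W=0$ the matrix $\mathcal A$ is diagonalizable. Its eigenvalues are $0$ (three times), $\pm c_T$ (twice each) and $\pm c_L$ (once each). These five values are distinct by \eqref{speeds}. So for small $W$ the spectrum splits into five clusters, uniformly in $\xi$.

\emph{The clusters at $0$ and $\pm c_L$.} The clusters at $\pm c_L$ are simple real eigenvalues. The cluster at $0$ has total multiplicity three. It contains the real eigenvalue corresponding to $\omega=0$, whose eigenspace has dimension at least three. So it consists of that single semisimple eigenvalue.

Let $E_1,E_2,E_3$ be the spectral projections of these three clusters. They are real and smooth in $(W,\xi)$. Since $\mathcal AE_j$ is a real multiple of $E_j$, each matrix $\mathcal AE_jE_j^{\mathsf T}$ is symmetric.

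\emph{The clusters at $\pm c_T$.} Let $\lambda$ range over a small closed complex disc centered at $\pm c_T$. For small $W$, the quantities $\omega$, $z\cdot z$ and $z\cdot\mathcal Pz$ do not vanish on this disc. Indeed, at $W=0$ they equal $\lambda$, $1$ and $(1+K)(\lambda^2-c_L^2)$.

Locally in $\xi$, choose a basis $t_1,t_2$ of $z^\perp$ that is holomorphic in $\lambda$ and real for real $\lambda$. Define
\[
\psi_j=t_j-\frac{z\cdot\mathcal Pt_j}{z\cdot\mathcal Pz}\,z,\qquad
\mathcal S_{ij}=t_i\cdot\mathcal P\psi_j=t_i\cdot\mathcal Pt_j-\frac{(t_i\cdot\mathcal Pz)(z\cdot\mathcal Pt_j)}{z\cdot\mathcal Pz}.
\]
By \eqref{acoustic}, the matrix $t_i\cdot\mathcal Pt_j$ is symmetric, and
\[
\begin{aligned}
t_i\cdot\mathcal Pz&=(\omega^2-\delta\,z\cdot z-d_2\,y\cdot z)\,(t_i\cdot y),\\
z\cdot\mathcal Pt_j&=(\omega^2-K\,z\cdot z-d_2\,y\cdot z)\,(t_j\cdot y).
\end{aligned}
\]
Hence $\mathcal S$ is symmetric.

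Let $\mathcal X(\lambda)$ be the $9\times2$ matrix whose $j$-th column is $(\varphi,\psi_j,\Pi)$, with $\varphi$ and $\Pi$ determined by $\psi_j$ as above. Since $z\cdot\mathcal P\psi_j=0$, we have $L\mathcal X=\mathcal Y\mathcal S$ for a holomorphic matrix $\mathcal Y$.

At $W=0$, with orthonormal $t_j$, we have $\mathcal S=(1+K)(\lambda^2-c_T^2)I$. So $\mathcal S$ is invertible on the boundary of the disc for small $W$. Integrating over that boundary, we set
\[
R_\pm=\pm\frac1{2\pi i}\oint\mathcal X\mathcal S^{-1}\mathcal X^{\mathsf T}\,d\lambda .
\]
The integrand does not depend on the choice of $t_1,t_2$. Therefore $R_\pm$ is defined for all unit vectors $\xi$. It is real, symmetric, and smooth in $(W,\xi)$.

The product
\[
(\lambda+\mathcal A)\,\mathcal X\mathcal S^{-1}\mathcal X^{\mathsf T}=(L^0)^{-1}\mathcal Y\mathcal X^{\mathsf T}
\]
is holomorphic in the disc. By Cauchy's theorem,
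\[
\mathcal AR_\pm=\mp\frac1{2\pi i}\oint\lambda\,\mathcal X\mathcal S^{-1}\mathcal X^{\mathsf T}\,d\lambda,
\]
and this matrix is symmetric. At $W=0$, the residue theorem gives
\[
R_\pm=\frac{\mathcal X\mathcal X^{\mathsf T}}{2(1+K)c_T}\Big|_{\lambda=\pm c_T}.
\]
This matrix is nonnegative, and its range is the kernel of $L(\pm c_T)$.

\emph{Conclusion.} Put
\[
R=\sum_{j=1}^3E_jE_j^{\mathsf T}+R_++R_- .
\]
At $W=0$, this is a sum of nonnegative matrices whose ranges span $\mathbb R^9$. By compactness of the unit sphere, $R$ is positive definite for all small $W$. Since $\mathcal AR$ is symmetric, so is
\[
R^{-1}\mathcal A=R^{-1}(\mathcal AR)R^{-1}.
\]
Thus $R^{-1}$, extended homogeneously in $\xi$, is a symmetrizer. In particular, the characteristic speeds are real. This completes the proof of Lemma \ref{reform}.

\begin{thebibliography}{99}\small
\bibitem{AT} K. Anguige and K. P. Tod. Isotropic cosmological singularities I. \emph{Ann. Physics} 276 (1999).
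\bibitem{Be} V. A. Belinski. Stabilization of the Friedmann big bang by the shear stresses. \emph{Phys. Rev. D} 88 (2013), 103521.
\bibitem{BK} V. A. Belinskii and I. M. Khalatnikov. Influence of viscosity on the character of cosmological evolution. \emph{Sov. Phys. JETP} 42 (1975).
\bibitem{BKL} V. A. Belinskii, I. M. Khalatnikov and E. M. Lifshitz. Oscillatory approach to a singular point in the relativistic cosmology. \emph{Adv. Phys.} 19 (1970).
\bibitem{BNK} V. A. Belinskii, E. S. Nikomarov and I. M. Khalatnikov. Investigation of the cosmological evolution of viscoelastic matter with causal thermodynamics. \emph{Sov. Phys. JETP} 50 (1979).
\bibitem{BDHNR} F. S. Bemfica, M. M. Disconzi, V. Hoang, J. Noronha and M. Radosz. Nonlinear constraints on relativistic fluids far from equilibrium. \emph{Phys. Rev. Lett.} 126 (2021), 222301.
\bibitem{BO1} F. Beyer and T. A. Oliynyk. Localized big bang stability for the Einstein-scalar field equations. \emph{Arch. Ration. Mech. Anal.} 248 (2024).
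\bibitem{BO2} F. Beyer and T. A. Oliynyk. Past stability of FLRW solutions to the Einstein-Euler-scalar field equations and their big bang singularities. \emph{Beijing J. Pure Appl. Math.} 1 (2024).
\bibitem{Cao} H. Cao. Nonlinear stability of linearly expanding Goldreich-Weber solutions for the Navier-Stokes-Poisson system with degenerate viscosity under radial perturbations. arXiv:2607.28960.
\bibitem{FU} D. Fajman and L. Urban. On the past maximal development of near-FLRW data for the Einstein scalar-field Vlasov system. Preprint, 2024.
\bibitem{FRS} G. Fournodavlos, I. Rodnianski and J. Speck. Stable big bang formation for Einstein's equations: the complete sub-critical regime. \emph{J. Amer. Math. Soc.} 36 (2023).
\bibitem{Fr} H. Friedrich. On the hyperbolicity of Einstein's and other gauge field equations. \emph{Comm. Math. Phys.} 100 (1985).
\bibitem{GQ} C. Ganguly and J. Quintin. Microphysical manifestations of viscosity and consequences for anisotropies in the very early universe. \emph{Phys. Rev. D} 105 (2022).
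\bibitem{GW} P. Goldreich and S. Weber. Homologously collapsing stellar cores. \emph{Astrophys. J.} 238 (1980).
\bibitem{GWa} S. W. Goode and J. Wainwright. Isotropic singularities in cosmological models. \emph{Class. Quantum Grav.} 2 (1985).
\bibitem{HL} W. A. Hiscock and L. Lindblom. Stability and causality in dissipative relativistic fluids. \emph{Ann. Physics} 151 (1983).
\bibitem{IS} W. Israel and J. M. Stewart. Transient relativistic thermodynamics and kinetic theory. \emph{Ann. Physics} 118 (1979).
\bibitem{LK} E. M. Lifshitz and I. M. Khalatnikov. Investigations in relativistic cosmology. \emph{Adv. Phys.} 12 (1963).
\bibitem{Liu} X. Liu. On the expanding configurations of viscous radiation gaseous stars: the isentropic model. \emph{Nonlinearity} 32 (2019).
\bibitem{Me1} G. M\'etivier. \emph{Para-differential Calculus and Applications to the Cauchy Problem for Nonlinear Systems}. Edizioni della Normale, 2008.
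\bibitem{Me2} G. M\'etivier. $L^2$ well-posed Cauchy problems and symmetrizability of first order systems. \emph{J. \'Ec. polytech. Math.} 1 (2014).
\bibitem{Mi} C. W. Misner. The isotropy of the universe. \emph{Astrophys. J.} 151 (1968).
\bibitem{OPR} H. Oude Groeniger, O. Petersen and H. Ringstr\"om. Formation of quiescent big bang singularities. Preprint, 2023.
\bibitem{Pe} R. Penrose. Singularities and time-asymmetry. In \emph{General Relativity: An Einstein Centenary Survey}. Cambridge University Press, 1979.
\bibitem{Ri} H. Ringstr\"om. The Bianchi IX attractor. \emph{Ann. Henri Poincar\'e} 2 (2001).
\bibitem{RiB} H. Ringstr\"om. \emph{The Cauchy Problem in General Relativity}. European Mathematical Society, 2009.
\bibitem{RS1} I. Rodnianski and J. Speck. Stable big bang formation in near-FLRW solutions to the Einstein-scalar field and Einstein-stiff fluid systems. \emph{Selecta Math.} 24 (2018).
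\bibitem{RS2} I. Rodnianski and J. Speck. On the nature of Hawking's incompleteness for the Einstein-vacuum equations: the regime of moderately spatially anisotropic initial data. \emph{J. Eur. Math. Soc.} 24 (2022).
\bibitem{Ta} M. E. Taylor. \emph{Pseudodifferential Operators and Nonlinear PDE}. Birkh\"auser, 1991.
\end{thebibliography}
\end{document}
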